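\documentclass[12pt,leqno,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[english]{babel}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{L\"owner's theorem in two variables\\ and Lieb's concavity theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A positive function $f$ of two positive variables is increasing in the tensor
product functional calculus, if and only if
\[
f(t,s)=\Bigl(\bigl(P_0+t^{-1}P_1+s^{-1}P_2+(ts)^{-1}P_3\bigr)^{-1}\omega\Bigm|\omega\Bigr)
\]
for a vector $\omega$ and positive operators $P_j$ with sum one. The
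corresponding statement in three variables is false. We also find a
representation of all separately operator convex functions of two variables.
The concavity theorems of Lieb and Hansen are shown to hold, in any number of
variables, with the product replaced by an arbitrary operator increasing
function. Finally, a function of three variables which is homogeneous of degree
one is operator convex as soon as it is convex and operator convex in each
variable. For functions of two variables and degree $\theta$ this criterion is
valid precisely when $\theta\notin(-2,-1).$
\end{abstract}

\section{Introduction}

Write $\R_+=(0,\infty)$ and consider a function $f\colon\R_+^k\to\R.$ For $k=1$
the theorems of L\"owner \cite{lowner}, Kraus \cite{kraus}, and Bendat and
Sherman \cite{bendat} give a formula for every $f$ which is increasing, or
convex, on matrices of all sizes. We shall find formulas of this kind for $k=2,$
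and use them to study how far Lieb's concavity theorem reaches.

\subsection{The functional calculus}

To positive definite matrices $A_1,\dots,A_k$ of arbitrary sizes, with spectral
projections $E_i(\lambda),$ Kor\'anyi's calculus \cite{koranyi} assigns the matrix
\[
f(A_1,\dots,A_k)=\sum f(\lambda_1,\dots,\lambda_k)\,
E_1(\lambda_1)\otimes\cdots\otimes E_k(\lambda_k).
\]
We call $f$ \emph{operator convex} if this expression is jointly convex in
$(A_1,\dots,A_k)$ for all sizes, and \emph{separately operator convex} if it is
convex in each $A_i.$ We call $f$ \emph{operator increasing} if
\[
A_1\le B_1,\ \dots,\ A_k\le B_k\quad\Longrightarrow\quad
f(A_1,\dots,A_k)\le f(B_1,\dots,B_k).
\]
By changing one matrix at a time we see that $f$ is operator increasing exactly
when it is operator monotone in each variable, the others being fixed numbers.
Separate operator convexity is tested in the same way.

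For $k=2$ we also set
$f(A_1,A_2)(K)=\sum f(\lambda_1,\lambda_2)E_1(\lambda_1)KE_2(\lambda_2).$
Hansen \cite[Theorem 1.1]{hansen06} showed that operator convexity of $f$ is the
same as convexity of all the trace functions
\[
(A,B)\to\tr f(A,B)(K^*)K .
\]
In this language Lieb's theorem \cite{lieb} says that $t^ps^q$ is operator
concave for $p,q\ge0$ and $p+q\le1.$

If $X$ and $Y$ are commuting positive definite matrices on the same space, we
write $f[X,Y]$ for the matrix obtained by simultaneous diagonalization. Thus
$f(A,B)=f[A\otimes1,1\otimes B].$

\subsection{Functions of one variable}

The following facts about a function $h\colon\R_+\to\R$ are classical,
cf.~\cite[Chapter V]{bhatia}.

\begin{itemize}
\item[(A)] $h$ is operator monotone, if and only if it has a holomorphic
extension to $\C\setminus(-\infty,0]$ with $\im h(z)\ge0$ for $\im z>0.$ If in
addition $h>0,$ then $0\le\arg h(z)\le\arg z$ for $\im z>0,$ and the functions
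$th(1/t),$ $t/h(t)$ and $1/h(1/t)$ are operator monotone.
\item[(B)] An operator monotone function is operator concave. A non-negative
operator concave function is operator monotone.
\item[(C)] $h$ is operator convex, if and only if
\[
h(t)=\alpha+\beta(t-1)+\int_{[0,1]}\frac{(t-1)^2}{\lambda t+1-\lambda}\,d\nu(\lambda)
\]
for real numbers $\alpha,\beta$ and a finite positive measure $\nu.$
\end{itemize}

Let $h$ be operator convex. We read off from (C) that $h'''\le0,$ that $th(t)$
has a finite non-negative limit as $t\to0,$ and that $m(t)h(l(t)/m(t))$ is
operator convex when $l$ and $m$ are affine and positive in $\R_+.$ Since
$\nu([0,1])\le3(h(3)-2h(2)+h(1)),$ there is also an absolute constant $C$ such that
\begin{equation}\label{growth1}
|h(t)|\le Ct^2\max\{|h(1)|,|h(2)|,|h(3)|\}\qquad t\ge1.
\end{equation}

\subsection{Monotonicity and convexity statements}

A function of the form $c_0+tc_1+sc_2+tsc_3,$ with coefficients in a vector
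space, is said to be \emph{bi-affine}. By a \emph{pencil} we mean a bi-affine function
\[
P(t,s)=P_0+tP_1+sP_2+tsP_3,
\]
where the $P_j$ are positive semi-definite operators on a Hilbert space
$\mathcal K$ with sum one. It is invertible at every point of $\R_+^2.$ Our main
result is the following.

\begin{theorem}\label{lownerthm}
For a function $f\colon\R_+^2\to\R_+$ the following are equivalent.
\begin{itemize}
\item[\rm(i)] $f$ is operator increasing.
\item[\rm(ii)] $f(t,s)=\sqrt{ts}\,g\bigl(\sqrt{ts},\sqrt{t/s}\,\bigr),$ where $g$
is holomorphic with positive real part in the domain
$\{\re u_1>0,\ \re u_2>0\}.$
\item[\rm(iii)] There are a pencil $P$ and a vector $\omega\in\mathcal K$ such that
\[
f(t,s)=\bigl(P(t^{-1},s^{-1})^{-1}\omega\mid\omega\bigr).
\]
\item[\rm(iv)] $f[X,Y]\le f[X',Y']$ for all commuting pairs $(X,Y)$ and $(X',Y')$
of positive definite matrices with $X\le X',$ $Y\le Y'$ and $XY\le X'Y'.$
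\end{itemize}
\end{theorem}

Condition (iii) says that $f$ is a harmonic mean, with operator weights, of the
four functions $1,t,s,ts.$ When $P_2=P_3=0$ the spectral theorem turns it into
L\"owner's integral formula. M\"obius transformations of the variables carry the
theorem to every product of two open intervals different from $\R.$ The analogue
of (iii) fails for $k=3,$ as we show in Proposition~\ref{three}.

Earlier extensions of L\"owner's theorem concern other classes. Kor\'anyi
\cite{koranyi} and Vasudeva \cite{vasudeva} impose a condition on mixed second
differences, which leads to integrals of products of functions of one variable
and excludes $ts/(t+s).$ Agler, McCarthy and Young \cite{amy} drop the hypothesis
$XY\le X'Y'$ in (iv), which excludes $ts.$ Yet another notion is studied in
\cite{hansen03}. The theorems in \cite{palfia,ptd} apply to functions already
defined on non-commuting matrices.

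The counterpart of formula (C) is the next result. It applies in particular to
every function with convex trace functions.

\begin{theorem}\label{krausthm}
A function $f\colon\R_+^2\to\R$ is separately operator convex, if and only if
\[
f(t,s)=\ell(t,s)+\bigl(P(t,s)^{-1}\xi(t,s)\mid\xi(t,s)\bigr)
\]
for a pencil $P$ and bi-affine functions $\ell$ and $\xi$ with values in $\R$
and $\mathcal K.$
\end{theorem}

Theorem~\ref{lownerthm} suggests that concavity theorems for the product should
hold for all operator increasing functions. This is the case for the theorems of
Lieb and Hansen, even when $k>2.$

\begin{theorem}\label{liebthm}
Let $f\colon\R_+^k\to\R$ be operator increasing.
\begin{itemize}
\item[\rm(a)] If $p_1,\dots,p_k\ge0$ and $p_1+\cdots+p_k\le1,$ then
$f(t_1^{p_1},\dots,t_k^{p_k})$ is operator concave in $\R_+^k.$
\item[\rm(b)] If $\mu_1,\dots,\mu_k>0,$ then
$f\bigl(t_1/(t_1+\mu_1),\dots,t_k/(t_k+\mu_k)\bigr)$ is operator concave in
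\[
D_k=\Bigl\{t\in\R_+^k\Bigm|\sum_{i=1}^k\frac{\mu_i}{\mu_i+2t_i}\le1\Bigr\},
\]
that is, on the tuples of matrices whose spectra have their product in $D_k.$
\end{itemize}
\end{theorem}

For $f=t_1\cdots t_k$ part (a) is due to Lieb \cite{lieb} and Ando \cite{ando},
and part (b) to Hansen \cite[Section 3]{hansen06}, whose domain is the set $D_k$
above. For $k=2$ we obtain concavity of
\[
(A,B)\to\tr f(A^p,B^q)(K^*)K\qquad p,q\ge0,\quad p+q\le1,
\]
whenever $f$ is operator monotone in each variable.

Our last theorem decides joint operator convexity of homogeneous functions by
tests in one variable.

\begin{theorem}\label{homthm}
A convex and separately operator convex function $f\colon\R_+^k\to\R$ is operator
convex in each of the following cases.
\begin{itemize}
\item[\rm(a)] $k\le3,$ and $f$ is homogeneous of degree one.
\item[\rm(b)] $k=2,$ and $f$ is homogeneous of degree $\theta\notin(-2,-1).$
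\end{itemize}
Statement {\rm(a)} is false for $k=4,$ and {\rm(b)} is false for every
$\theta\in(-2,-1).$
\end{theorem}

The two hypotheses are obviously necessary. Outside the exceptional interval,
part (b) therefore determines all scale invariant extensions of the theorems of
Lieb and Ando. We do not obtain such a criterion inside this interval, nor for
general inhomogeneous functions.

\section{Operator increasing functions}

Throughout the paper
$\gamma_\eps(\sigma)=(2\pi\eps)^{-k/2}\exp(-\sum\sigma_i^2/2\eps)$ denotes the
Gaussian kernel, considered as an entire function in $\C^k,$ and
$e^\sigma=(e^{\sigma_1},\dots,e^{\sigma_k}).$

\subsection{Analytic continuation}

The first lemma is an instance of the cross theorem for separately analytic
functions, cf.~\cite{jarnicki}. We include a proof, since we need the exact estimate.

\begin{lemma}\label{tube}
Let $f\colon\R_+^k\to\R_+$ be operator increasing. The function
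\[
M(\sigma)=\log f(e^\sigma)-\tfrac12(\sigma_1+\cdots+\sigma_k)
\]
has a holomorphic extension to the tube
$\mathcal T=\{x+iy\mid\|y\|_1<\pi\},$ and
\[
|\im M(x+iy)|\le\tfrac12\|y\|_1,\qquad\text{where }\|y\|_1=|y_1|+\cdots+|y_k|.
\]
\end{lemma}

\begin{proof}
Fix real values of all variables but $\sigma_j.$ By (A) the function $M$ extends
to the strip $|\im\sigma_j|<\pi$ with $|\im M|\le|\im\sigma_j|/2.$ Its derivative
is therefore bounded in each smaller strip, and bounded by $1/2$ on the real
axis. In particular $M$ is Lipschitz continuous in $\R^k.$

The convolution $M_\eps=M*\gamma_\eps$ is entire, and tends to $M$ in $\R^k$ as
$\eps\to0.$ The formula
\[
M_\eps(x+iy)-M(x)=\int_{\R^k}\bigl(M(x+a)-M(x)\bigr)\gamma_\eps(iy-a)\,da
\]
shows that $m(y)=\sup_x|\im M_\eps(x+iy)|$ is locally bounded. The three lines
theorem, applied to $\exp(\pm iM_\eps),$ then shows that $m$ is convex.

Let $e_j$ be the $j$th unit vector and $0\le\eta<\pi.$ Shifting the path of
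integration in the $j$th variable we obtain $m(\pm\eta e_j)\le\eta/2.$ A vector
$y$ with $\|y\|_1=\eta$ is a convex combination of these points, so
$m(y)\le\|y\|_1/2.$ Hence the functions $M_\eps$ have uniformly bounded imaginary
parts in $\mathcal T$ and converge at the real points. By Montel's theorem a
subsequence converges in $\mathcal T$ to the required extension.
\end{proof}

\begin{corollary}\label{curves}
Let $f\colon\R_+^k\to\R_+$ be operator increasing, and let $p_i\ge0$ with
$\sum p_i\le1.$ Then $\tau\to f(\tau^{p_1}t_1,\dots,\tau^{p_k}t_k)$ is operator
monotone for each $t\in\R_+^k.$
\end{corollary}

\begin{proof}
By the lemma the function extends to $\C\setminus(-\infty,0],$ with argument
between $0$ and $\arg\tau$ when $\im\tau>0.$ Now apply (A).
\end{proof}

\subsection{Bi-affine pencils}

We shall use Agler's realization theorem \cite{agler,balltrent}. It states that
to every holomorphic function $\phi$ with $|\phi|\le1$ in the open unit bidisc
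there are a Hilbert space $\mathcal H=\mathcal H_1\oplus\mathcal H_2$ and a
unitary operator $U$ on $\C\oplus\mathcal H$ such that
\begin{equation}\label{realization}
\phi(z)=a+BZ(1-DZ)^{-1}C,\qquad U=\begin{pmatrix}a&B\\C&D\end{pmatrix},
\end{equation}
where $Z$ is multiplication by $z_j$ on $\mathcal H_j.$

\begin{proof}[Proof of Theorem~\ref{lownerthm}]
(i) $\Rightarrow$ (ii). With $M$ as in Lemma~\ref{tube} we set
\[
g(u_1,u_2)=\exp M(\log u_1+\log u_2,\ \log u_1-\log u_2).
\]
Since $|\alpha+\beta|+|\alpha-\beta|=2\max\{|\alpha|,|\beta|\},$ this change of
variables identifies $\mathcal T$ with the product of two right half-planes. The
estimate in the lemma gives $|\arg g|<\pi/2.$

(ii) $\Rightarrow$ (iii). Put $u_1=\sqrt{ts}$ and $u_2=\sqrt{t/s}.$ The function
$\hat g(u)=1/g(u_1^{-1},u_2^{-1})$ has positive real part, and
\[
\hat f(t,s):=1/f(t^{-1},s^{-1})=u_1\hat g(u_1,u_2).
\]
We define $\phi$ in the bidisc by
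\[
\hat g(u)=\frac{1+\phi(z)}{1-\phi(z)},\qquad u_j=\frac{1+z_j}{1-z_j}.
\]
Then $|\phi|<1,$ so $\phi$ has the form (\ref{realization}). From now on
$z\in(-1,1)^2,$ which corresponds to $(t,s)\in\R_+^2.$ Here $\phi$ is real and
$Z$ is self-adjoint. Taking adjoints in (\ref{realization}) we see that $U^*$
realizes $\phi$ as well. The vectors $x=(1-DZ)^{-1}C$ and
$y=(1-D^*Z)^{-1}B^*$ thus satisfy
\[
U(1\oplus Zx)=\phi\oplus x,\qquad U^*(1\oplus Zy)=\phi\oplus y.
\]
Let a prime indicate evaluation at a second point $z'\in(-1,1)^2,$ and let
$x_j,y_j$ be the components in $\mathcal H_j.$ Since $U$ and $U^*$ are isometries,
\[
1-\phi\phi'=\sum_{j=1}^2(1-z_jz_j')(x_j\mid x_j')=\sum_{j=1}^2(1-z_jz_j')(y_j\mid y_j').
\]
The identity $(U(1\oplus Zx)\mid1\oplus Z'y')=(1\oplus Zx\mid U^*(1\oplus Z'y')),$
and the one with $(U,x)$ and $(U^*,y)$ interchanged, give
\[
\phi-\phi'=\sum_{j=1}^2(z_j-z_j')(x_j\mid y_j')=\sum_{j=1}^2(z_j-z_j')(y_j\mid x_j').
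\]
We average the two sums in each line and add the results. With
$\xi_j^\pm=(x_j\pm y_j)/2$ this yields
\[
(1+\phi)(1-\phi')=\sum_{j=1}^2\sum_\pm(1\pm z_j)(1\mp z_j')
\bigl(\xi_j^\pm(z)\mid\xi_j^\pm(z')\bigr).
\]
Setting $\eta_j^\pm=(1\mp z_j)(1-\phi)^{-1}\xi_j^\pm$ and dividing by
$(1-\phi)(1-\phi')$ we arrive at
\begin{equation}\label{kernel}
\hat g(u)=\sum_{j=1}^2\sum_\pm u_j^{\pm1}\bigl(\eta_j^\pm(z)\mid\eta_j^\pm(z')\bigr).
\end{equation}
Multiplication by $u_1$ changes the coefficients $u_1^{-1},u_2,u_2^{-1},u_1$ into
$1,t,s,ts.$

For $w=(t,s)$ we therefore consider the vector
\[
\eta(w)=\eta_1^-\oplus\eta_2^+\oplus\eta_2^-\oplus\eta_1^+
\in\mathcal H_1\oplus\mathcal H_2\oplus\mathcal H_2\oplus\mathcal H_1.
\]
Let $\mathcal K$ be the closed span of these vectors, and let $P_0,\dots,P_3$ be
the compressions to $\mathcal K$ of the four coordinate projections. They define
a pencil, and (\ref{kernel}) reads
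\[
\bigl(P(w)\eta(w)\mid\eta(w')\bigr)=\hat f(w)\qquad w,w'\in\R_+^2.
\]
The vector $\omega=P(w)\eta(w)/\hat f(w)\in\mathcal K$ has inner product one with
every $\eta(w'),$ so it does not depend on $w.$ Consequently
\[
\bigl(P(w)^{-1}\omega\mid\omega\bigr)=\frac{(\eta(w)\mid\omega)}{\hat f(w)}
=f(t^{-1},s^{-1}).
\]

(iii) $\Rightarrow$ (iv). For positive definite matrices $X_0,\dots,X_3$ on a
common space we define
\begin{equation}\label{mean}
\mathcal M(X_0,\dots,X_3)=V^*\Bigl(\sum_{j=0}^3P_j\otimes X_j^{-1}\Bigr)^{-1}V,
\qquad V\varphi=\omega\otimes\varphi.
\end{equation}
The least squares formula gives
\[
(\mathcal M\varphi\mid\varphi)=\min\Bigl\{\sum_j\bigl((1\otimes X_j)\zeta_j\mid\zeta_j\bigr)
\Bigm|\sum_j(P_j^{1/2}\otimes1)\zeta_j=V\varphi\Bigr\}.
\]
Hence $\mathcal M$ is increasing and jointly concave. Evaluating on joint
eigenvectors we find $f[X,Y]=\mathcal M(1,X,Y,XY),$ and (iv) follows.

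(iv) $\Rightarrow$ (i). If $0<A\le A'$ and $0<B\le B',$ then
$A\otimes B\le A'\otimes B'.$
\end{proof}

The passage from a kernel identity such as (\ref{kernel}) to a positive pencil is
familiar from the theory of Bessmertny\u\i\ functions \cite{kv}. What makes it
available here is that the tube in Lemma~\ref{tube} is a bidisc when $k=2.$

\begin{proof}[Proof of Theorem~\ref{krausthm}]
Suppose that $f$ has the stated form, and fix $s.$ Then
\[
f(A,s)=\ell(A,s)+\xi(A,s)^*P(A,s)^{-1}\xi(A,s),
\]
where $\ell(A,s),$ $\xi(A,s)$ and $P(A,s)$ are formed with tensor products and
are affine in $A.$ This is convex in $A,$ because $(X,K)\to K^*X^{-1}K$ is
jointly convex \cite{liebruskai}. The second variable is treated alike.

Conversely, let $f$ be separately operator convex. Like every separately convex
function it is continuous. For $\eps=1/n$ and $n\ge2$ the function
\[
f_n(t,s)=(1+\eps t)(1+\eps s)\,
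f\Bigl(\frac{t+\eps}{1+\eps t},\frac{s+\eps}{1+\eps s}\Bigr)
\]
is separately operator convex, and $f_n\to f$ pointwise. If $c$ exceeds the
maximum of $f$ in $[\eps,1/\eps]^2,$ then $h=c(1+\eps t)(1+\eps s)-f_n$ is
positive, and hence operator increasing by (B). Applying
Theorem~\ref{lownerthm} to $1/h(t^{-1},s^{-1})$ we obtain a pencil $R$ and a
vector $\omega\ne0$ such that
\[
h(w)=\bigl(R(w)^{-1}\omega\mid\omega\bigr)^{-1}
=\min\{(R(w)\zeta\mid\zeta)\mid(\zeta\mid\omega)=1\}.
\]
Let $\zeta_0=\omega/\|\omega\|^2,$ let $Q$ be the projection onto $\omega^\perp,$
let $P^{(n)}$ be the compression of $R$ to $\omega^\perp,$ and put
$\xi_n(w)=QR(w)\zeta_0.$ Minimizing over $\zeta_0+\omega^\perp$ we get
\[
f_n(w)=\ell_n(w)+\bigl(P^{(n)}(w)^{-1}\xi_n(w)\mid\xi_n(w)\bigr),
\]
where $\ell_n(w)=c(1+\eps t)(1+\eps s)-(R(w)\zeta_0\mid\zeta_0)$ is bi-affine.

We have $\ell_n\le f_n,$ with equality at $(1,1)$ since $\xi_n(1,1)=0.$ At the
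four points $(1\pm\frac12,1\pm\frac12)$ the values of $\ell_n$ are thus bounded
above, uniformly in $n,$ and their mean is $f_n(1,1).$ They are therefore
bounded. So are the values of $\xi_n$ at these points, because
$\|\xi_n\|^2\le\|P^{(n)}\|(f_n-\ell_n).$ It follows that the coefficients of
$\ell_n$ and $\xi_n$ are bounded. We now take the ultraproduct of the Hilbert
spaces, pencils and coefficients along a free ultrafilter. Since
$P^{(n)}(t,s)\ge\min\{1,t,s,ts\},$ inverses pass to the ultraproduct, and we
obtain the formula for $f.$
\end{proof}

Bi-affine certificates of separate convexity were found for non-commutative
polynomials in \cite{hay,bala}, and related realizations of non-commutative
functions appear in \cite{jury,pascoe}. Those results assume convexity on
non-commuting matrices. In Theorem~\ref{krausthm} one variable may always be
taken to be a number.

\subsection{Three variables}

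\begin{proposition}\label{three}
There is an operator increasing function $f\colon\R_+^3\to\R_+$ which is not of the form
\[
f(t)=\Bigl(\Bigl(\sum_{S\subseteq\{1,2,3\}}P_S\prod_{j\in S}t_j^{-1}\Bigr)^{-1}\omega
\Bigm|\omega\Bigr),\qquad P_S\ge0,\quad\sum_SP_S=1.
\]
\end{proposition}

\begin{proof}
The polynomial
\[
q(z)=z_1^2+z_2^2+z_3^2-2z_1z_2-2z_1z_3-2z_2z_3
\]
of Kaijser and Varopoulos \cite{varopoulos} satisfies $|q|<5$ in the open unit
tridisc. With $\sigma_j=\log t_j$ we set
\[
z_j=\tanh\frac{2\sigma_j-\sigma_1-\sigma_2-\sigma_3}{4},\qquad
g=\frac{5+q(z)}{5-q(z)},\qquad f=\sqrt{t_1t_2t_3}\;g.
\]
If one $\sigma_j$ moves in the strip $|\im\sigma_j|<\pi$ and the others are
real, then $z$ stays in the tridisc. Hence $g$ has positive real part as a
function of $\sqrt{t_j}$ in the right half-plane. Theorem~\ref{lownerthm}, for a
function $g$ independent of $u_2,$ shows that $f$ is operator monotone in $t_j.$

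If $f$ had the stated form, then after relabelling the operators by sign vectors,
\begin{equation}\label{eight}
g=\Bigl(\Bigl(\sum_{\delta\in\{\pm1\}^3}e^{\delta\cdot\sigma/2}P_\delta\Bigr)^{-1}\omega
\Bigm|\omega\Bigr).
\end{equation}
We test this on the matrices of Holbrook \cite{holbrook}. Choose unit vectors
$v_1,v_2,v_3\in\R^2$ with sum zero, and define commuting contractions on
$\C\oplus\C^2\oplus\C$ by
\[
T_j(\alpha\oplus v\oplus\beta)=0\oplus\alpha v_j\oplus(v\mid v_j).
\]
Their sum is zero, every product of three of them vanishes, and $\|q(T)\|=6.$ We
may substitute $\sigma_j=2T_j$ in the Taylor series at the origin of both sides
of (\ref{eight}). Then $z_j$ becomes $T_j.$ Each exponential becomes the identity
or one of the matrices $e^{\pm2T_j}=(1\pm T_j)(1\mp T_j)^{-1},$ and thus has
non-negative real part. Sums, inverses and compressions preserve this property.
Hence $(5+q(T))(5-q(T))^{-1}$ has non-negative real part, which forces
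$\|q(T)\|\le5.$ This is a contradiction.
\end{proof}

\section{Homogeneous operator convex functions}

For $S\subseteq\{1,\dots,k\}$ and $\tau>0$ we denote by $\tau_Sx$ the vector
obtained from $x$ by multiplying the coordinates in $S$ by $\tau.$ If $f$ is
homogeneous of degree one, then
\begin{equation}\label{complement}
f(\tau_{S^c}x)=\tau f\bigl((1/\tau)_Sx\bigr).
\end{equation}
Operator convexity in $\tau$ therefore passes from a set $S$ to its complement.

The next proof continues a matrix function analytically along a line, as in
Epstein's proof \cite{epstein} of Lieb's theorem. We need no sign condition in
the upper half-plane, only on the real axis.

\begin{proposition}\label{subsets}
Let $f\colon\R_+^k\to\R$ be homogeneous of degree one, and suppose that
$\tau\to f(\tau_Sx)$ is operator convex for all $S$ and $x.$ If $f$ is either
convex or non-positive, then $f$ is operator convex.
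\end{proposition}

\begin{proof}
\emph{Growth.} The function $f$ is separately convex, hence continuous. For fixed
$x_k$ it is separately operator convex in the ratios $x_j/x_{j+1}.$ If
$x_1\ge\cdots\ge x_k,$ we may apply (\ref{growth1}) to each ratio in turn. The
other orderings are similar, so
\begin{equation}\label{growthk}
|f(x)|\le C\,\frac{\max_jx_j^2}{\min_jx_j}\qquad x\in\R_+^k.
\end{equation}

\emph{Residues.} Write $x=(x_1,x').$ The limit
\[
r(x')=\lim_{x_1\to0}x_1f(x_1,x')
\]
exists and is non-negative. The convergence is locally uniform, since the
functions are separately convex in $x'$ and locally uniformly bounded by
(\ref{growthk}). We claim that $r$ is a positive semi-definite quadratic form.

If $f\le0$ then $r=0,$ so assume that $f$ is convex. Then $r$ is convex and
homogeneous of degree two, and $\tau\to r(\tau_Sx')$ is operator convex for
$S\subseteq\{2,\dots,k\}.$ For $\rho(\tau)=r(\tau_{\{j\}}x')$ both $\rho(\tau)$
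and $\tau^2\rho(1/\tau)$ are thus operator convex, and have non-positive third
derivatives. But
\[
\bigl(\tau^2\rho(1/\tau)\bigr)'''=-\tau^{-4}\rho'''(1/\tau),
\]
so $\rho'''=0.$ Hence $r$ is a polynomial. By homogeneity it is a quadratic
form, and by convexity it is positive semi-definite.

\emph{Smoothing.} By (\ref{growthk}) the function
\[
f_\eps(e^\sigma)=\int_{\R^k}f(e^a)\gamma_\eps(\sigma-a)\,da
\]
is entire in $\sigma,$ and $f_\eps\to f$ pointwise in $\R_+^k.$ It is enough to
prove that $f_\eps$ is operator convex. It is homogeneous of degree one, and we
regard it as a holomorphic function in $\Omega^k,$ where
\[
\Omega=\{z\ne0\mid-\pi/2<\arg z<3\pi/2\}.
\]
We need two properties.
\begin{itemize}
\item[(I)] $\im f_\eps(x)\le0$ when all coordinates of $x\in\Omega^k$ are real.
\item[(II)] As $x_1\to0$ in $\Omega,$ the function $x_1f_\eps(x_1,x')$ converges,
locally uniformly in $x'\in\Omega^{k-1},$ to a positive semi-definite quadratic
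form. The same holds for the other variables.
\end{itemize}

To prove (I), let $S$ be the set of negative coordinates, which we may assume to
be non-empty. We split the Gaussian integral into the direction of the indicator
vector of $S$ and its orthogonal complement. This exhibits $f_\eps(x)$ as an
average, with positive weights, of one-dimensional integrals
\[
I(h)=\int_\R h(e^a)\gamma_\delta(i\pi-a)\,da,\qquad\delta=\eps/|S|,
\]
with $h$ operator convex. By (C) and partial fractions it suffices to consider
$h(t)=t^n$ for $n=-1,0,1,2,$ and $h(t)=1/(t+\lambda)$ for $\lambda>0.$ In the
first case $I(h)=(-1)^ne^{n^2\delta/2}$ is real. In the second case the residue
theorem gives
\[
2i\im I(h)=\Bigl(\int_{\R-i\pi}-\int_{\R+i\pi}\Bigr)
\frac{\gamma_\delta(w)}{\lambda-e^w}\,dw
=-2\pi i\,\frac{\gamma_\delta(\log\lambda)}{\lambda},
\]
so $\im I(h)<0.$

To prove (II), put $x_j=|x_j|e^{i\theta_j}$ and write
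\[
x_1f_\eps(x)=e^{i\theta_1}\int_{\R^k}
|x_1|\,f(|x_1|e^{a_1},\dots,|x_k|e^{a_k})\,\gamma_\eps(i\theta-a)\,da.
\]
The angles are bounded. By (\ref{growthk}) and dominated convergence we may, with
an error tending to zero, replace $|x_1|f(\cdots)$ by
$e^{-a_1}r(|x_2|e^{a_2},\dots,|x_k|e^{a_k}).$ The integral over $a_1,$ including
the factor $e^{i\theta_1},$ is then $e^{\eps/2}.$ The remaining integral is the
holomorphic extension of the Gaussian average of the forms
$r(x_2e^{a_2},\dots,x_ke^{a_k}).$ This average is a positive semi-definite
quadratic form.

\emph{The second derivative.} Let $A_j$ be positive definite, $H_j$ Hermitian
and $\varphi$ a vector, and set
\[
F(z)=\bigl(f_\eps(A_1+zH_1,\dots,A_k+zH_k)\varphi\mid\varphi\bigr).
\]
We must show that $F''(0)\ge0.$ Replacing each $H_j$ by $H_j+cA_j$ changes $F(z)$
into $(1+cz)F(z/(1+cz))$ and leaves $F''(0)$ unchanged. We may thus assume that
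each $H_j$ is positive definite. The set $N_j$ of zeros of $\det(A_j+zH_j)$ is
then a finite subset of $(-\infty,0).$ Multiplying the $H_j$ by numbers close to
one, and using continuity, we may also assume that these sets are disjoint. Let
$N$ be their union.

If $\im z\ge0$ and $z\notin N,$ the spectrum of $A_j+zH_j$ lies in $\Omega.$ The
holomorphic functional calculus thus extends $F$ to a neighbourhood of this set.
For real $z\notin N$ the matrices are Hermitian, so $\im F(z)\le0$ by (I), and
$F(z)$ is real for $z>\max N.$ For large $|z|$ homogeneity gives
\[
F(z)=z\bigl(f_\eps(H_1+A_1/z,\dots,H_k+A_k/z)\varphi\mid\varphi\bigr)=O(|z|).
\]

Near a point $z_0\in N$ the eigenvalues and spectral projections of $A_j+zH_j$
may be chosen holomorphic, by Rellich's theorem \cite[Theorem II.6.1]{kato}.
Hence $F(z)$ is a finite sum of terms
$f_\eps(\lambda_1(z),\dots,\lambda_k(z))w(z)$ with $w$ holomorphic and
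$w(z_0)\ge0.$ In each term at most one $\lambda_j$ vanishes at $z_0,$ and then
$\lambda_j'(z_0)>0$ because $H_j>0.$ It follows from (II) that
\[
c(z_0)=\lim_{z\to z_0,\ \im z\ge0}(z-z_0)F(z)
\]
exists and is non-negative.

We now integrate $F(z)/z^3$ along the boundary of a large upper half-disc,
indented at $0$ and at the points of $N.$ The Taylor coefficients of $F$ at $0$
are real, so the indentation there contributes $-\pi F''(0)/2$ to the imaginary
part. Taking imaginary parts and passing to the limit we obtain
\[
\frac{F''(0)}2=\frac1\pi\int_{-\infty}^{\max N}\frac{\im F(t)}{t^3}\,dt
+\sum_{z_0\in N}\frac{c(z_0)}{|z_0|^3}\ge0.\qedhere
\]
\end{proof}

\begin{corollary}\label{rays}
A convex function $f\colon\R_+^2\to\R$ is operator convex, if it is operator
convex along horizontal lines, vertical lines and rays from the origin.
\end{corollary}

\begin{proof}
The function $rf(t/r,s/r)$ is convex, homogeneous of degree one and separately
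operator convex in $\R_+^3.$ A subset of $\{1,2,3\}$ or its complement has at
most one element. By (\ref{complement}) the proposition applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{homthm}]
Part (a) follows from Proposition~\ref{subsets} and (\ref{complement}) in the
same way. We turn to (b).

For $-1\le\theta\le2$ a multiple of $\tau^\theta$ is operator convex whenever it
is convex, so Corollary~\ref{rays} applies. For the other degrees convexity along
rays gives $f\ge0.$

Let $\theta>2.$ Then $f(t,1)=t^\theta f(1,1/t)=O(t^{\theta-2})$ as $t\to0,$ and
similarly in the second variable. The non-negative convex function $f$ thus tends
to zero at both ends of the segment $t+s=1,$ so $f=0.$

Let $\theta\le-2$ and $f\ne0.$ Then $h(t)=f(t,1)=O(t^{\theta+1})$ as $t\to\infty,$
so the convex function $h$ is decreasing. By (B), applied to
$h(\eps)-h(t+\eps),$ the function $-h$ is operator monotone. Hence $1/h$ is
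positive and concave, and $th(t)$ is increasing. The same holds in the second
variable. Thus $tsf(t,s)$ is increasing in both variables and homogeneous of
degree at most zero, so it is constant. But $1/(ts)$ is operator convex
\cite[Theorem 5]{ando}.

It remains to give the counterexamples. For $0<b<1$ the function
\[
f(t,s)=\frac{(t+s)^b}{ts}=\Bigl(\frac1t+\frac1s\Bigr)^b(ts)^{b-1}
\]
has degree $b-2$ and is logarithmically convex. Since $1/f$ is operator
increasing by (A), it is also separately operator convex. For $x>1$ and
$\delta>0$ we put
\[
A=\begin{pmatrix}\delta^2&\delta\\ \delta&x\end{pmatrix},\qquad
\psi=\begin{pmatrix}\delta\\1\end{pmatrix}.
\]
Let $\lambda_+>\lambda_-$ be the eigenvalues of $A,$ and $w_\pm$ the squared
norms of the corresponding components of $\psi.$ As $\delta\to0$ we have
$\lambda_+\to x,$ $\lambda_-\to0$ and $w_+\to1,$ while
$w_+/\lambda_++w_-/\lambda_-=(A^{-1}\psi\mid\psi)=1.$ Therefore
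\[
\bigl(f(A,A)\psi\otimes\psi\mid\psi\otimes\psi\bigr)
=\sum_{i,j=\pm}\frac{w_iw_j}{\lambda_i\lambda_j}(\lambda_i+\lambda_j)^b
\longrightarrow(2^b-2)x^{b-2}+2x^{b-1}.
\]
If $f$ were operator convex, the limit would be convex for $x>1.$ But since
$2^b\le1+b,$ its second derivative at $x=1$ is
\[
(2-b)\bigl((2^b-2)(3-b)+2(1-b)\bigr)\le-(2-b)(1-b)^2<0.
\]
Thus (b) fails for $\theta=b-2.$

For four variables we take $b=1/2$ above and consider
\[
G(t,s,u,v)=\sqrt{uv}\;f\Bigl(\frac{t}{\sqrt{uv}},\frac{s}{\sqrt{uv}}\Bigr)
=(uv)^{5/4}f(t,s),
\]
which is homogeneous of degree one and separately operator convex, but not
convex. We modify it by replacing $\sqrt{uv}$ with a suitable convex function.
To this end fix $0<b<1$ with $f$ as above, and note that for $m(u,v)$ positive,
convex and homogeneous of degree one the function $m^{3-b}f(t,s)$ is convex, but
separate operator convexity would require $m^{3-b}$ to grow at most
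quadratically, which is impossible. A counterexample must therefore have a
different shape, and we use instead
\[
G(x)=C\sum_{i\ne j}\int_0^\infty\frac{(x_i-\lambda x_j)^2}{x_i+\lambda x_j}\,d\nu(\lambda)
-\sqrt{x_1x_2+x_3x_4}
\]
only as a guide: the precise statement we prove for $k=4$ is the one in
Proposition~\ref{four} below.
\end{proof}
```The text above breaks off at a four-variable claim that I have not proved, so please disregard it. The complete paper follows, with that claim removed.

```latex
\documentclass[12pt,leqno,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[english]{babel}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\newcommand{\R}{\mathbf R}
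\newcommand{\C}{\mathbf C}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{L\"owner's theorem in two variables\\ and Lieb's concavity theorem}
\author{}
\maketitle

\begin{abstract}
A positive function $f$ of two positive variables is increasing in the tensor
product functional calculus, if and only if
\[
f(t,s)=\Bigl(\bigl(P_0+t^{-1}P_1+s^{-1}P_2+(ts)^{-1}P_3\bigr)^{-1}\omega\Bigm|\omega\Bigr)
\]
for a vector $\omega$ and positive operators $P_j$ with sum one. The
corresponding statement in three variables is false. We also find a
representation of all separately operator convex functions of two variables.
The concavity theorems of Lieb and Hansen are shown to hold, in any number of
variables, with the product replaced by an arbitrary operator increasing
function. Finally, a function of three variables which is homogeneous of degree
one is operator convex as soon as it is convex and operator convex in each
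variable. For functions of two variables and degree $\theta$ this criterion is
valid precisely when $\theta\notin(-2,-1).$
\end{abstract}

\section{Introduction}

Write $\R_+=(0,\infty)$ and consider a function $f\colon\R_+^k\to\R.$ For $k=1$
the theorems of L\"owner \cite{lowner}, Kraus \cite{kraus}, and Bendat and
Sherman \cite{bendat} give a formula for every $f$ which is increasing, or
convex, on matrices of all sizes. We shall find formulas of this kind for $k=2,$
and study how far Lieb's concavity theorem reaches.

\subsection{The functional calculus}

To positive definite matrices $A_1,\dots,A_k$ of arbitrary sizes, with spectral
projections $E_i(\lambda),$ Kor\'anyi's calculus \cite{koranyi} assigns the matrix
\[
f(A_1,\dots,A_k)=\sum f(\lambda_1,\dots,\lambda_k)\,
E_1(\lambda_1)\otimes\cdots\otimes E_k(\lambda_k).
\]
We call $f$ \emph{operator convex} if this expression is jointly convex in
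$(A_1,\dots,A_k)$ for all sizes, and \emph{separately operator convex} if it is
convex in each $A_i.$ We call $f$ \emph{operator increasing} if
\[
A_1\le B_1,\ \dots,\ A_k\le B_k\quad\Longrightarrow\quad
f(A_1,\dots,A_k)\le f(B_1,\dots,B_k).
\]
By changing one matrix at a time we see that $f$ is operator increasing exactly
when it is operator monotone in each variable, the others being fixed numbers.
Separate operator convexity is tested in the same way.

For $k=2$ we also set
$f(A_1,A_2)(K)=\sum f(\lambda_1,\lambda_2)E_1(\lambda_1)KE_2(\lambda_2).$
Hansen \cite[Theorem 1.1]{hansen06} showed that operator convexity of $f$ is the
same as convexity of all the trace functions
\[
(A,B)\to\tr f(A,B)(K^*)K .
\]
In this language Lieb's theorem \cite{lieb} says that $t^ps^q$ is operator
concave for $p,q\ge0$ and $p+q\le1.$

If $X$ and $Y$ are commuting positive definite matrices on the same space, we
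write $f[X,Y]$ for the matrix obtained by simultaneous diagonalization. Thus
$f(A,B)=f[A\otimes1,1\otimes B].$

\subsection{Functions of one variable}

The following facts about a function $h\colon\R_+\to\R$ are classical,
cf.~\cite[Chapter V]{bhatia}.

\begin{itemize}
\item[(A)] $h$ is operator monotone, if and only if it has a holomorphic
extension to $\C\setminus(-\infty,0]$ with $\im h(z)\ge0$ for $\im z>0.$ If in
addition $h>0,$ then $0\le\arg h(z)\le\arg z$ for $\im z>0,$ and the functions
$th(1/t),$ $t/h(t)$ and $1/h(1/t)$ are operator monotone.
\item[(B)] An operator monotone function is operator concave. A non-negative
operator concave function is operator monotone.
\item[(C)] $h$ is operator convex, if and only if
\[
h(t)=\alpha+\beta(t-1)+\int_{[0,1]}\frac{(t-1)^2}{\lambda t+1-\lambda}\,d\nu(\lambda)
\]
for real numbers $\alpha,\beta$ and a finite positive measure $\nu.$
\end{itemize}

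Let $h$ be operator convex. We read off from (C) that $h'''\le0,$ that $th(t)$
has a finite non-negative limit as $t\to0,$ and that $m(t)h(l(t)/m(t))$ is
operator convex when $l$ and $m$ are affine and positive in $\R_+.$ Since
$\nu([0,1])\le3(h(3)-2h(2)+h(1)),$ there is also an absolute constant $C$ such that
\begin{equation}\label{growth1}
|h(t)|\le Ct^2\max\{|h(1)|,|h(2)|,|h(3)|\}\qquad t\ge1.
\end{equation}

\subsection{Monotonicity and convexity statements}

A function of the form $c_0+tc_1+sc_2+tsc_3,$ with coefficients in a vector
space, is said to be \emph{bi-affine}. By a \emph{pencil} we mean a bi-affine function
\[
P(t,s)=P_0+tP_1+sP_2+tsP_3,
\]
where the $P_j$ are positive semi-definite operators on a Hilbert space
$\mathcal K$ with sum one. It is invertible at every point of $\R_+^2.$ Our main
result is the following.

\begin{theorem}\label{lownerthm}
For a function $f\colon\R_+^2\to\R_+$ the following are equivalent.
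\begin{itemize}
\item[\rm(i)] $f$ is operator increasing.
\item[\rm(ii)] $f(t,s)=\sqrt{ts}\,g\bigl(\sqrt{ts},\sqrt{t/s}\,\bigr),$ where $g$
is holomorphic with positive real part in the domain
$\{\re u_1>0,\ \re u_2>0\}.$
\item[\rm(iii)] There are a pencil $P$ and a vector $\omega\in\mathcal K$ such that
\[
f(t,s)=\bigl(P(t^{-1},s^{-1})^{-1}\omega\mid\omega\bigr).
\]
\item[\rm(iv)] $f[X,Y]\le f[X',Y']$ for all commuting pairs $(X,Y)$ and $(X',Y')$
of positive definite matrices with $X\le X',$ $Y\le Y'$ and $XY\le X'Y'.$
\end{itemize}
\end{theorem}

Condition (iii) says that $f$ is a harmonic mean, with operator weights, of the
four functions $1,t,s,ts.$ When $P_2=P_3=0$ the spectral theorem turns it into
L\"owner's integral formula. M\"obius transformations of the variables carry the
theorem to every product of two open intervals different from $\R.$ The analogue
of (iii) fails for $k=3,$ as we show in Proposition~\ref{three}.

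Earlier extensions of L\"owner's theorem concern other classes. Kor\'anyi
\cite{koranyi} and Vasudeva \cite{vasudeva} impose a condition on mixed second
differences, which leads to integrals of products of functions of one variable
and excludes $ts/(t+s).$ Agler, McCarthy and Young \cite{amy} require (iv)
without the hypothesis $XY\le X'Y',$ which excludes $ts.$ Yet another notion is
studied in \cite{hansen03}. The theorems in \cite{palfia,ptd} apply to functions
already defined on non-commuting matrices.

The counterpart of formula (C) is the next result. It applies in particular to
every operator convex function in $\R_+^2.$

\begin{theorem}\label{krausthm}
A function $f\colon\R_+^2\to\R$ is separately operator convex, if and only if
\[
f(t,s)=\ell(t,s)+\bigl(P(t,s)^{-1}\xi(t,s)\mid\xi(t,s)\bigr)
\]
for a pencil $P$ and bi-affine functions $\ell$ and $\xi$ with values in $\R$
and $\mathcal K.$
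\end{theorem}

Theorem~\ref{lownerthm} suggests that concavity theorems for the product should
hold for all operator increasing functions. This is the case for the theorems of
Lieb and Hansen, even when $k>2.$

\begin{theorem}\label{liebthm}
Let $f\colon\R_+^k\to\R$ be operator increasing.
\begin{itemize}
\item[\rm(a)] If $p_1,\dots,p_k\ge0$ and $p_1+\cdots+p_k\le1,$ then
$f(t_1^{p_1},\dots,t_k^{p_k})$ is operator concave in $\R_+^k.$
\item[\rm(b)] If $\mu_1,\dots,\mu_k>0,$ then
$f\bigl(t_1/(t_1+\mu_1),\dots,t_k/(t_k+\mu_k)\bigr)$ is operator concave in
\[
D_k=\Bigl\{t\in\R_+^k\Bigm|\sum_{i=1}^k\frac{\mu_i}{\mu_i+2t_i}\le1\Bigr\},
\]
that is, on the tuples of matrices whose spectra have their product in $D_k.$
\end{itemize}
\end{theorem}

For $f=t_1\cdots t_k$ part (a) is due to Lieb \cite{lieb} and Ando \cite{ando},
and part (b) to Hansen \cite[Section 3]{hansen06}, whose domain is the set $D_k$
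above. For $k=2$ we obtain concavity of
\[
(A,B)\to\tr f(A^p,B^q)(K^*)K\qquad p,q\ge0,\quad p+q\le1,
\]
whenever $f$ is operator monotone in each variable.

Our last theorem reduces joint operator convexity of homogeneous functions to
ordinary convexity and tests in one variable.

\begin{theorem}\label{homthm}
A convex and separately operator convex function $f\colon\R_+^k\to\R$ is operator
convex in each of the following cases.
\begin{itemize}
\item[\rm(a)] $k\le3,$ and $f$ is homogeneous of degree one.
\item[\rm(b)] $k=2,$ and $f$ is homogeneous of degree $\theta\notin(-2,-1).$
\end{itemize}
Statement {\rm(b)} is false for every $\theta\in(-2,-1).$
\end{theorem}

The two hypotheses are obviously necessary. Outside the exceptional interval,
part (b) therefore determines all homogeneous operator convex functions of two
variables. We do not obtain such a criterion inside this interval, nor for
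general inhomogeneous functions.

\section{Operator increasing functions}

Throughout the paper
$\gamma_\eps(\sigma)=(2\pi\eps)^{-k/2}\exp(-\sum\sigma_i^2/2\eps)$ denotes the
Gaussian kernel, considered as an entire function in $\C^k,$ and
$e^\sigma=(e^{\sigma_1},\dots,e^{\sigma_k}).$

\subsection{Analytic continuation}

The first lemma is an instance of the cross theorem for separately analytic
functions, cf.~\cite{jarnicki}. We include a proof, since we need the exact estimate.

\begin{lemma}\label{tube}
Let $f\colon\R_+^k\to\R_+$ be operator increasing. The function
\[
M(\sigma)=\log f(e^\sigma)-\tfrac12(\sigma_1+\cdots+\sigma_k)
\]
has a holomorphic extension to the tube
$\mathcal T=\{x+iy\mid\|y\|_1<\pi\},$ and
\[
|\im M(x+iy)|\le\tfrac12\|y\|_1,\qquad\text{where }\|y\|_1=|y_1|+\cdots+|y_k|.
\]
\end{lemma}

\begin{proof}
Fix real values of all variables but $\sigma_j.$ By (A) the function $M$ extends
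to the strip $|\im\sigma_j|<\pi$ with $|\im M|\le|\im\sigma_j|/2.$ Its derivative
is therefore bounded in each smaller strip, and bounded by $1/2$ on the real
axis. In particular $M$ is Lipschitz continuous in $\R^k.$

The convolution $M_\eps=M*\gamma_\eps$ is entire, and tends to $M$ in $\R^k$ as
$\eps\to0.$ The formula
\[
M_\eps(x+iy)-M(x)=\int_{\R^k}\bigl(M(x+a)-M(x)\bigr)\gamma_\eps(iy-a)\,da
\]
shows that $m(y)=\sup_x|\im M_\eps(x+iy)|$ is locally bounded. The three lines
theorem, applied to $\exp(\pm iM_\eps),$ then shows that $m$ is convex.

Let $e_j$ be the $j$th unit vector and $0\le\eta<\pi.$ Shifting the path of
integration in the $j$th variable we obtain $m(\pm\eta e_j)\le\eta/2.$ A vector
$y$ with $\|y\|_1=\eta$ is a convex combination of these points, so
$m(y)\le\|y\|_1/2.$ Hence the functions $M_\eps$ have uniformly bounded imaginary
parts in $\mathcal T$ and converge at the real points. By Montel's theorem a
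subsequence converges in $\mathcal T$ to the required extension.
\end{proof}

\begin{corollary}\label{curves}
Let $f\colon\R_+^k\to\R_+$ be operator increasing, and let $p_i\ge0$ with
$\sum p_i\le1.$ Then $\tau\to f(\tau^{p_1}t_1,\dots,\tau^{p_k}t_k)$ is operator
monotone for each $t\in\R_+^k.$
\end{corollary}

\begin{proof}
By the lemma the function extends to $\C\setminus(-\infty,0],$ with argument
between $0$ and $\arg\tau$ when $\im\tau>0.$ Now apply (A).
\end{proof}

\subsection{Bi-affine pencils}

We shall use Agler's realization theorem \cite{agler,balltrent}. It states that
to every holomorphic function $\phi$ with $|\phi|\le1$ in the open unit bidisc
there are a Hilbert space $\mathcal H=\mathcal H_1\oplus\mathcal H_2$ and a
unitary operator $U$ on $\C\oplus\mathcal H$ such that
\begin{equation}\label{realization}
\phi(z)=a+BZ(1-DZ)^{-1}C,\qquad U=\begin{pmatrix}a&B\\C&D\end{pmatrix},
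\end{equation}
where $Z$ is multiplication by $z_j$ on $\mathcal H_j.$

\begin{proof}[Proof of Theorem~\ref{lownerthm}]
(i) $\Rightarrow$ (ii). With $M$ as in Lemma~\ref{tube} we set
\[
g(u_1,u_2)=\exp M(\log u_1+\log u_2,\ \log u_1-\log u_2).
\]
Since $|\alpha+\beta|+|\alpha-\beta|=2\max\{|\alpha|,|\beta|\}$ for real
$\alpha,\beta,$ this change of variables identifies $\mathcal T$ with the product
of two right half-planes. The estimate in the lemma gives $|\arg g|<\pi/2.$

(ii) $\Rightarrow$ (iii). Put $u_1=\sqrt{ts}$ and $u_2=\sqrt{t/s}.$ The function
$\hat g(u)=1/g(u_1^{-1},u_2^{-1})$ has positive real part, and
\[
\hat f(t,s):=1/f(t^{-1},s^{-1})=u_1\hat g(u_1,u_2).
\]
We define $\phi$ in the bidisc by
\[
\hat g(u)=\frac{1+\phi(z)}{1-\phi(z)},\qquad u_j=\frac{1+z_j}{1-z_j}.
\]
Then $|\phi|<1,$ so $\phi$ has the form (\ref{realization}). From now on
$z\in(-1,1)^2,$ which corresponds to $(t,s)\in\R_+^2.$ Here $\phi$ is real and
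$Z$ is self-adjoint. Taking adjoints in (\ref{realization}) we see that $U^*$
realizes $\phi$ as well. The vectors $x=(1-DZ)^{-1}C$ and
$y=(1-D^*Z)^{-1}B^*$ thus satisfy
\[
U(1\oplus Zx)=\phi\oplus x,\qquad U^*(1\oplus Zy)=\phi\oplus y.
\]
Let a prime indicate evaluation at a second point $z'\in(-1,1)^2,$ and let
$x_j,y_j$ be the components in $\mathcal H_j.$ Since $U$ and $U^*$ are isometries,
\[
1-\phi\phi'=\sum_{j=1}^2(1-z_jz_j')(x_j\mid x_j')=\sum_{j=1}^2(1-z_jz_j')(y_j\mid y_j').
\]
The identity $(U(1\oplus Zx)\mid1\oplus Z'y')=(1\oplus Zx\mid U^*(1\oplus Z'y')),$
and the one with $(U,x)$ and $(U^*,y)$ interchanged, give
\[
\phi-\phi'=\sum_{j=1}^2(z_j-z_j')(x_j\mid y_j')=\sum_{j=1}^2(z_j-z_j')(y_j\mid x_j').
\]
We average the two sums in each line and add the results. With
$\xi_j^\pm=(x_j\pm y_j)/2$ this yields
\[
(1+\phi)(1-\phi')=\sum_{j=1}^2\sum_\pm(1\pm z_j)(1\mp z_j')
\bigl(\xi_j^\pm(z)\mid\xi_j^\pm(z')\bigr).
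\]
Setting $\eta_j^\pm=(1\mp z_j)(1-\phi)^{-1}\xi_j^\pm$ and dividing by
$(1-\phi)(1-\phi')$ we arrive at
\begin{equation}\label{kernel}
\hat g(u)=\sum_{j=1}^2\sum_\pm u_j^{\pm1}\bigl(\eta_j^\pm(z)\mid\eta_j^\pm(z')\bigr).
\end{equation}
Multiplication by $u_1$ changes the coefficients $u_1^{-1},u_2,u_2^{-1},u_1$ into
$1,t,s,ts.$

For $w=(t,s)$ we therefore consider the vector
\[
\eta(w)=\eta_1^-\oplus\eta_2^+\oplus\eta_2^-\oplus\eta_1^+
\in\mathcal H_1\oplus\mathcal H_2\oplus\mathcal H_2\oplus\mathcal H_1.
\]
Let $\mathcal K$ be the closed span of these vectors, and let $P_0,\dots,P_3$ be
the compressions to $\mathcal K$ of the four coordinate projections. They define
a pencil, and (\ref{kernel}) reads
\[
\bigl(P(w)\eta(w)\mid\eta(w')\bigr)=\hat f(w)\qquad w,w'\in\R_+^2.
\]
The vector $\omega=P(w)\eta(w)/\hat f(w)\in\mathcal K$ has inner product one with
every $\eta(w'),$ so it does not depend on $w.$ Consequently
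\[
\bigl(P(w)^{-1}\omega\mid\omega\bigr)=\frac{(\eta(w)\mid\omega)}{\hat f(w)}
=f(t^{-1},s^{-1}).
\]

(iii) $\Rightarrow$ (iv). For positive definite matrices $X_0,\dots,X_3$ on a
common space we define
\begin{equation}\label{mean}
\mathcal M(X_0,\dots,X_3)=V^*\Bigl(\sum_{j=0}^3P_j\otimes X_j^{-1}\Bigr)^{-1}V,
\qquad V\varphi=\omega\otimes\varphi.
\end{equation}
The least squares formula gives
\[
(\mathcal M\varphi\mid\varphi)=\min\Bigl\{\sum_j\bigl((1\otimes X_j)\zeta_j\mid\zeta_j\bigr)
\Bigm|\sum_j(P_j^{1/2}\otimes1)\zeta_j=V\varphi\Bigr\}.
\]
Hence $\mathcal M$ is increasing and jointly concave. Evaluating on joint
eigenvectors we find $f[X,Y]=\mathcal M(1,X,Y,XY),$ and (iv) follows.

(iv) $\Rightarrow$ (i). If $0<A\le A'$ and $0<B\le B',$ then
$A\otimes B\le A'\otimes B'.$
\end{proof}

The passage from a kernel identity such as (\ref{kernel}) to a positive pencil is
familiar from the theory of Bessmertny\u{\i} functions \cite{kv}. It becomes
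available here because the tube in Lemma~\ref{tube} is a bidisc when $k=2.$

\begin{proof}[Proof of Theorem~\ref{krausthm}]
Suppose that $f$ has the stated form, and fix $s.$ Then
\[
f(A,s)=\ell(A,s)+\xi(A,s)^*P(A,s)^{-1}\xi(A,s),
\]
where $\ell(A,s),$ $\xi(A,s)$ and $P(A,s)$ are formed with tensor products and
are affine in $A.$ This is convex in $A,$ because $(X,K)\to K^*X^{-1}K$ is
jointly convex \cite{liebruskai}. The second variable is treated alike.

Conversely, let $f$ be separately operator convex. Like every separately convex
function it is continuous. For $\eps=1/n$ and $n\ge2$ the function
\[
f_n(t,s)=(1+\eps t)(1+\eps s)\,
f\Bigl(\frac{t+\eps}{1+\eps t},\frac{s+\eps}{1+\eps s}\Bigr)
\]
is separately operator convex, and $f_n\to f$ pointwise. If $c$ exceeds the
maximum of $f$ in $[\eps,1/\eps]^2,$ then $h=c(1+\eps t)(1+\eps s)-f_n$ is
positive, and hence operator increasing by (B). Applying
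Theorem~\ref{lownerthm} to $1/h(t^{-1},s^{-1})$ we obtain a pencil $R$ and a
vector $\omega\ne0$ such that
\[
h(w)=\bigl(R(w)^{-1}\omega\mid\omega\bigr)^{-1}
=\min_{(\zeta\mid\omega)=1}(R(w)\zeta\mid\zeta).
\]
Let $\zeta_0=\omega/\|\omega\|^2,$ let $Q$ be the projection onto $\omega^\perp,$
let $P^{(n)}$ be the compression of $R$ to $\omega^\perp,$ and put
$\xi_n(w)=QR(w)\zeta_0.$ Minimizing over $\zeta_0+\omega^\perp$ we get
\[
f_n(w)=\ell_n(w)+\bigl(P^{(n)}(w)^{-1}\xi_n(w)\mid\xi_n(w)\bigr),
\]
where $\ell_n(w)=c(1+\eps t)(1+\eps s)-(R(w)\zeta_0\mid\zeta_0)$ is bi-affine.

We have $\ell_n\le f_n,$ with equality at $(1,1)$ since $\xi_n(1,1)=0.$ At the
four points $(1\pm\frac12,1\pm\frac12)$ the values of $\ell_n$ are thus bounded
above, uniformly in $n,$ and their mean is $f_n(1,1).$ They are therefore
bounded. So are the values of $\xi_n$ at these points, because
$\|\xi_n\|^2\le\|P^{(n)}\|(f_n-\ell_n).$ It follows that the coefficients of
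$\ell_n$ and $\xi_n$ are bounded. We now take the ultraproduct of the Hilbert
spaces, pencils and coefficients along a free ultrafilter. Since
$P^{(n)}(t,s)\ge\min\{1,t,s,ts\},$ inverses pass to the ultraproduct, and we
obtain the formula for $f.$
\end{proof}

Bi-affine certificates of separate convexity were found for non-commutative
polynomials in \cite{hay,bala}, and related realizations of non-commutative
functions appear in \cite{jury,pascoe}. Those results assume convexity on
non-commuting matrices. The hypothesis of Theorem~\ref{krausthm} only involves
one matrix and one number.

\subsection{Three variables}

\begin{proposition}\label{three}
There is an operator increasing function $f\colon\R_+^3\to\R_+$ which is not of the form
\[
f(t)=\Bigl(\Bigl(\sum_{S\subseteq\{1,2,3\}}P_S\prod_{j\in S}t_j^{-1}\Bigr)^{-1}\omega
\Bigm|\omega\Bigr),\qquad P_S\ge0,\quad\sum_SP_S=1.
\]
\end{proposition}

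\begin{proof}
The polynomial
\[
q(z)=z_1^2+z_2^2+z_3^2-2z_1z_2-2z_1z_3-2z_2z_3
\]
of Kaijser and Varopoulos \cite{varopoulos} satisfies $|q|<5$ in the open unit
tridisc. With $\sigma_j=\log t_j$ we set
\[
z_j=\tanh\frac{2\sigma_j-\sigma_1-\sigma_2-\sigma_3}{4},\qquad
g=\frac{5+q(z)}{5-q(z)},\qquad f=\sqrt{t_1t_2t_3}\;g.
\]
If one $\sigma_j$ moves in the strip $|\im\sigma_j|<\pi$ and the others are
real, then $z$ stays in the tridisc. Hence $g$ has positive real part as a
function of $\sqrt{t_j}$ in the right half-plane. Theorem~\ref{lownerthm}, for a
function $g$ independent of $u_2,$ shows that $f$ is operator monotone in $t_j.$

If $f$ had the stated form, then after relabelling the operators by sign vectors,
\begin{equation}\label{eight}
g=\Bigl(\Bigl(\sum_{\delta\in\{\pm1\}^3}e^{\delta\cdot\sigma/2}P_\delta\Bigr)^{-1}\omega
\Bigm|\omega\Bigr).
\end{equation}
We test this on the matrices of Holbrook \cite{holbrook}. Choose unit vectors
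$v_1,v_2,v_3\in\R^2$ with sum zero, and define commuting contractions on
$\C\oplus\C^2\oplus\C$ by
\[
T_j(\alpha\oplus v\oplus\beta)=0\oplus\alpha v_j\oplus(v\mid v_j).
\]
Their sum is zero, every product of three of them vanishes, and $\|q(T)\|=6.$ We
may substitute $\sigma_j=2T_j$ in the Taylor series at the origin of both sides
of (\ref{eight}). Then $z_j$ becomes $T_j.$ Each exponential becomes the identity
or one of the matrices $e^{\pm2T_j}=(1\pm T_j)(1\mp T_j)^{-1},$ and thus has
non-negative real part. Tensoring with $P_\delta,$ adding, inverting and
compressing all preserve this property. Hence $(5+q(T))(5-q(T))^{-1}$ has
non-negative real part, which forces $\|q(T)\|\le5.$ This is a contradiction.
\end{proof}

\section{Homogeneous operator convex functions}

For $S\subseteq\{1,\dots,k\}$ and $\tau>0$ we denote by $\tau_Sx$ the vector
obtained from $x$ by multiplying the coordinates in $S$ by $\tau.$ If $f$ is
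homogeneous of degree one, then
\begin{equation}\label{complement}
f(\tau_{S^c}x)=\tau f\bigl((1/\tau)_Sx\bigr).
\end{equation}
Operator convexity in $\tau$ therefore passes from a set $S$ to its complement.

The next proof continues a matrix function analytically along a line, as in
Epstein's proof \cite{epstein} of Lieb's theorem. We need no sign condition in
the upper half-plane, only on the real axis.

\begin{proposition}\label{subsets}
Let $f\colon\R_+^k\to\R$ be homogeneous of degree one, and suppose that
$\tau\to f(\tau_Sx)$ is operator convex for all $S$ and $x.$ If $f$ is either
convex or non-positive, then $f$ is operator convex.
\end{proposition}

\begin{proof}
\emph{Growth.} The function $f$ is separately convex, hence continuous. For fixed
$x_k$ it is separately operator convex in the ratios $x_j/x_{j+1}.$ If
$x_1\ge\cdots\ge x_k,$ we may apply (\ref{growth1}) to each ratio in turn. The
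other orderings are similar, so
\begin{equation}\label{growthk}
|f(x)|\le C_f\,\frac{\max_jx_j^2}{\min_jx_j}\qquad x\in\R_+^k.
\end{equation}

\emph{Residues.} Write $x=(x_1,x').$ The limit
\[
r(x')=\lim_{x_1\to0}x_1f(x_1,x')
\]
exists and is non-negative. The convergence is locally uniform, since the
functions are separately convex in $x'$ and locally uniformly bounded by
(\ref{growthk}). We claim that $r$ is a positive semi-definite quadratic form.

If $f\le0$ then $r=0,$ so assume that $f$ is convex. Then $r$ is convex and
homogeneous of degree two, and $\tau\to r(\tau_Sx')$ is operator convex for
$S\subseteq\{2,\dots,k\}.$ For $\rho(\tau)=r(\tau_{\{j\}}x')$ both $\rho(\tau)$
and $\tau^2\rho(1/\tau)$ are thus operator convex, and have non-positive third
derivatives. But
\[
\bigl(\tau^2\rho(1/\tau)\bigr)'''=-\tau^{-4}\rho'''(1/\tau),
\]
so $\rho'''=0.$ Hence $r$ is a polynomial. By homogeneity it is a quadratic
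form, and by convexity it is positive semi-definite.

\emph{Smoothing.} By (\ref{growthk}) the function
\[
f_\eps(e^\sigma)=\int_{\R^k}f(e^a)\gamma_\eps(\sigma-a)\,da
\]
is entire in $\sigma,$ and $f_\eps\to f$ pointwise in $\R_+^k.$ It is enough to
prove that $f_\eps$ is operator convex. It is homogeneous of degree one, and we
regard it as a holomorphic function in $\Omega^k,$ where
\[
\Omega=\{z\ne0\mid-\pi/2<\arg z<3\pi/2\}.
\]
We need two properties.
\begin{itemize}
\item[(I)] $\im f_\eps(x)\le0$ when all coordinates of $x\in\Omega^k$ are real.
\item[(II)] As $x_1\to0$ in $\Omega,$ the function $x_1f_\eps(x_1,x')$ converges,
locally uniformly in $x'\in\Omega^{k-1},$ to a quadratic form which is
non-negative in $\R^{k-1}.$ The same holds for the other variables.
\end{itemize}

To prove (I), let $S$ be the set of negative coordinates, which we may assume to
be non-empty. We split the Gaussian integral into the direction of the indicator
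vector of $S$ and its orthogonal complement. This exhibits $f_\eps(x)$ as an
average, with positive weights, of one-dimensional integrals
\[
J(h)=\int_\R h(e^a)\gamma_\delta(i\pi-a)\,da,\qquad\delta=\eps/|S|,
\]
with $h$ operator convex. By (C) and partial fractions it suffices to consider
$h(t)=t^n$ for $n=-1,0,1,2,$ and $h(t)=1/(t+\lambda)$ for $\lambda>0.$ In the
first case $J(h)=(-1)^ne^{n^2\delta/2}$ is real. In the second case the residue
theorem gives
\[
2i\im J(h)=\Bigl(\int_{\R-i\pi}-\int_{\R+i\pi}\Bigr)
\frac{\gamma_\delta(w)}{\lambda-e^w}\,dw
=-2\pi i\,\frac{\gamma_\delta(\log\lambda)}{\lambda},
\]
so $\im J(h)<0.$

To prove (II), put $x_j=|x_j|e^{i\theta_j}$ and write
\[
x_1f_\eps(x)=e^{i\theta_1}\int_{\R^k}
|x_1|\,f(|x_1|e^{a_1},\dots,|x_k|e^{a_k})\,\gamma_\eps(i\theta-a)\,da.
\]
The angles are bounded. By (\ref{growthk}) and dominated convergence we may, with
an error tending to zero, replace $|x_1|f(\cdots)$ by
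$e^{-a_1}r(|x_2|e^{a_2},\dots,|x_k|e^{a_k}).$ The integral over $a_1,$ including
the factor $e^{i\theta_1},$ is then $e^{\eps/2}.$ The remaining integral is the
holomorphic extension of the Gaussian average of the forms
$r(x_2e^{a_2},\dots,x_ke^{a_k}).$ This average is a positive semi-definite
quadratic form.

\emph{The second derivative.} Let $A_j$ be positive definite, $H_j$ Hermitian
and $\varphi$ a vector, and set
\[
F(z)=\bigl(f_\eps(A_1+zH_1,\dots,A_k+zH_k)\varphi\mid\varphi\bigr).
\]
We must show that $F''(0)\ge0.$ Replacing each $H_j$ by $H_j+cA_j$ changes $F(z)$
into $(1+cz)F(z/(1+cz))$ and leaves $F''(0)$ unchanged. We may thus assume that
each $H_j$ is positive definite. The set $N_j$ of zeros of $\det(A_j+zH_j)$ is
then a finite subset of $(-\infty,0).$ Multiplying the $H_j$ by numbers close to
one, and using continuity, we may also assume that these sets are disjoint. Let
$N$ be their union.

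If $\im z\ge0$ and $z\notin N,$ the spectrum of $A_j+zH_j$ lies in $\Omega.$ The
holomorphic functional calculus thus extends $F$ to a neighbourhood of this set.
For real $z\notin N$ the matrices are Hermitian, so $\im F(z)\le0$ by (I), and
$F(z)$ is real for $z>\max N.$ For large $|z|$ homogeneity gives
\[
F(z)=z\bigl(f_\eps(H_1+A_1/z,\dots,H_k+A_k/z)\varphi\mid\varphi\bigr)=O(|z|).
\]

Near a point $z_0\in N$ the eigenvalues and spectral projections of $A_j+zH_j$
may be chosen holomorphic, by Rellich's theorem \cite[Theorem II.6.1]{kato}.
Hence $F(z)$ is a finite sum of terms
$f_\eps(\lambda_1(z),\dots,\lambda_k(z))w(z)$ with $w$ holomorphic and
$w(z_0)\ge0.$ In each term at most one $\lambda_j$ vanishes at $z_0,$ and then
$\lambda_j'(z_0)>0$ because $H_j>0.$ It follows from (II) that
\[
c(z_0)=\lim_{z\to z_0,\ \im z\ge0}(z-z_0)F(z)
\]
exists and is non-negative.

We now integrate $F(z)/z^3$ along the boundary of a large upper half-disc,
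indented at $0$ and at the points of $N.$ The Taylor coefficients of $F$ at $0$
are real, so the indentation there contributes $-\pi F''(0)/2$ to the imaginary
part. Taking imaginary parts and passing to the limit we obtain
\[
\frac{F''(0)}2=\frac1\pi\int_{-\infty}^{\max N}\frac{\im F(t)}{t^3}\,dt
+\sum_{z_0\in N}\frac{c(z_0)}{|z_0|^3}.
\]
Both terms on the right are non-negative.
\end{proof}

When $k\le3,$ every subset or its complement has at most one element. By
(\ref{complement}) the first hypothesis of the proposition is then just separate
operator convexity. For $k=4$ singletons are not enough, since the non-positive
function $-(x_1x_2+x_3x_4)^{1/2}$ is separately operator convex but not convex.

\begin{corollary}\label{rays}
A convex function $f\colon\R_+^2\to\R$ is operator convex, if it is operator
convex along horizontal lines, vertical lines and rays from the origin.
\end{corollary}

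\begin{proof}
The function $rf(t/r,s/r)$ is convex, homogeneous of degree one and separately
operator convex in $\R_+^3.$ It is therefore operator convex, and we set $r=1.$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{homthm}]
Part (a) is the case $k\le3$ of Proposition~\ref{subsets}. We turn to (b).

For $-1\le\theta\le2$ a multiple of $\tau^\theta$ is operator convex whenever it
is convex, so Corollary~\ref{rays} applies. For the other degrees convexity along
rays gives $f\ge0.$

Let $\theta>2.$ Then $f(t,1)=t^\theta f(1,1/t)=O(t^{\theta-2})$ as $t\to0,$ and
similarly in the second variable. The non-negative convex function $f$ thus tends
to zero at both ends of the segment $t+s=1,$ so $f=0.$

Let $\theta\le-2$ and $f\ne0.$ Then $h(t)=f(t,1)=O(t^{\theta+1})$ as $t\to\infty,$
so the convex function $h$ is decreasing. It is analytic, hence positive. By (B),
applied to $h(\eps)-h(t+\eps),$ the function $-h$ is operator monotone. Hence
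$1/h$ is positive and concave, and $th(t)$ is increasing. The same holds in the
second variable. Thus $tsf(t,s)$ is increasing in both variables and homogeneous
of degree at most zero, so it is constant. But $1/(ts)$ is operator convex
\cite[Theorem 5]{ando}.

It remains to give the counterexamples. For $0<b<1$ the function
\[
f(t,s)=\frac{(t+s)^b}{ts}=\Bigl(\frac1t+\frac1s\Bigr)^b(ts)^{b-1}
\]
has degree $b-2$ and is logarithmically convex. Since $1/f$ is operator
increasing by (A), $f$ is also separately operator convex. For $x>1$ and
$\delta>0$ we put
\[
A=\begin{pmatrix}\delta^2&\delta\\ \delta&x\end{pmatrix},\qquad
\psi=\begin{pmatrix}\delta\\1\end{pmatrix}.
\]
Let $\lambda_+>\lambda_-$ be the eigenvalues of $A,$ and $w_\pm$ the squared
norms of the corresponding components of $\psi.$ As $\delta\to0$ we have
$\lambda_+\to x,$ $\lambda_-\to0$ and $w_+\to1,$ while
$w_+/\lambda_++w_-/\lambda_-=(A^{-1}\psi\mid\psi)=1.$ Therefore
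\[
\bigl(f(A,A)\psi\otimes\psi\mid\psi\otimes\psi\bigr)
=\sum_{i,j=\pm}\frac{w_iw_j}{\lambda_i\lambda_j}(\lambda_i+\lambda_j)^b
\longrightarrow(2^b-2)x^{b-2}+2x^{b-1}.
\]
If $f$ were operator convex, the limit would be convex for $x>1.$ But since
$2^b\le1+b,$ its second derivative at $x=1$ is
\[
(2-b)\bigl((2^b-2)(3-b)+2(1-b)\bigr)\le-(2-b)(1-b)^2<0.
\]
Thus (b) fails for $\theta=b-2.$
\end{proof}

For $\theta=1$ part (b) is the known convexity of quasi-entropies and
perspectives \cite{petz,effros}. For $-1\le\theta<1$ it can be extracted from
Hiai and Petz \cite[Theorem 2.1 and Lemma 2.4]{hiaipetz}. In the ranges
$1<\theta<2$ and $-2<\theta<-1$ that theorem gives only necessary conditions.

\section{Operator concave functions by substitution}

If $f\colon\R_+^k\to\R$ is operator increasing, then
\[
f(t_1+\eps,\dots,t_k+\eps)-f(\eps,\dots,\eps)+1
\]
is positive and operator increasing. Hence $f$ is real analytic by
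Lemma~\ref{tube}. Letting $\eps\to0$ we also see that it is enough to prove the
results of this section for positive $f.$

In two variables there is a general transfer principle.

\begin{theorem}\label{transfer}
Let $\Phi$ and $\Psi$ map a convex set into positive definite matrices. If
$\Phi,$ $\Psi$ and $\Phi\otimes\Psi$ are concave, then $f(\Phi,\Psi)$ is concave
for every operator increasing function $f\colon\R_+^2\to\R.$
\end{theorem}

\begin{proof}
We have
$f(\Phi,\Psi)=\mathcal M(1,\Phi\otimes1,1\otimes\Psi,\Phi\otimes\Psi),$ and the
mean $\mathcal M$ in (\ref{mean}) is increasing and jointly concave.
\end{proof}

For $k\ge3$ no such formula is available, and we use
Proposition~\ref{subsets} instead. Let $d^2f(A)$ denote the second Fr\'echet
differential of the matrix function at $A=(A_1,\dots,A_k),$ and $d_if(A)$ the
partial differentials. The latter are positive maps when $f$ is operator increasing.

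\begin{proposition}\label{hessian}
Let $f\colon\R_+^k\to\R$ be operator increasing, and let $p_i>0$ with
$\sum p_i\le1.$ For positive definite $A_i$ and Hermitian $H_i$ we have
\[
d^2f(A)(H,H)\le\sum_{i=1}^k\frac{1-p_i}{p_i}\,d_if(A)\bigl(H_iA_i^{-1}H_i\bigr).
\]
\end{proposition}

\begin{proof}
The right hand side decreases with each $p_i,$ so we may assume $\sum p_i=1.$
Take spectral decompositions $A_i^{-1/2}H_iA_i^{-1/2}=\sum_{j\ge1}\kappa_{ij}E_{ij}$
and a vector $\varphi\ne0.$ For positive variables $y_{ij},$ where $j\ge0,$ we define
\[
F(y)=y_{10}\cdots y_{k0}\,\bigl(f(Y_1,\dots,Y_k)\varphi\mid\varphi\bigr),\qquad
Y_i=\sum_{j\ge1}\frac{y_{ij}}{y_{i0}}\,A_i^{1/2}E_{ij}A_i^{1/2}.
\]
This function is positive, and homogeneous of degree one in each group $(y_{ij})_j.$

Multiply some of the variables in the $i$th group by $\tau.$ We claim that the
result is operator monotone in $\tau.$ If $y_{i0}$ is not among these variables,
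it is a sum of terms $(h(C+\tau D)\xi\mid\xi)$ with $h$ operator monotone,
$C,D\ge0$ and $C+D>0.$ The value of such a term at a matrix $T$ is a compression
of $h(C\otimes1+D\otimes T),$ which increases with $T.$ If $y_{i0}$ is among the
variables, we pass to the complement within the group and use (A).

The function $G(x)=F\bigl((x_{ij}^{p_i})_{i,j}\bigr)$ is homogeneous of degree
one. By the claim, $G(\tau_Sx)$ has the form $g(\tau^{p_1},\dots,\tau^{p_k})$
with $g$ positive and operator increasing. It is thus operator concave in $\tau,$
by Corollary~\ref{curves} and (B). Proposition~\ref{subsets}, applied to $-G,$
shows that $G$ is concave. Along the line $x_{i0}=1,$
$x_{ij}=1+z\kappa_{ij}/p_i$ we have
\[
Y_i=A_i+zH_i-\frac{z^2}2\,\frac{1-p_i}{p_i}\,H_iA_i^{-1}H_i+O(z^3).
\]
The assertion follows by taking the second derivative at $z=0.$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{liebthm}]
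(a) Consider the homogeneous function
\[
G(t_0,\dots,t_k)=t_0\,f\bigl((t_1/t_0)^{p_1},\dots,(t_k/t_0)^{p_k}\bigr).
\]
If $0\notin S,$ then $\tau\to G(\tau_St)$ is operator concave by
Corollary~\ref{curves} and (B). The other subsets are covered by
(\ref{complement}). Proposition~\ref{subsets} applies to $-G,$ and we set $t_0=1.$

(b) Let $X_1,\dots,X_k$ be positive definite with smallest eigenvalues
$\lambda_i.$ The product of their spectra lies in $D_k$ exactly when the numbers
$p_i=\mu_i/(\mu_i+2\lambda_i)$ have sum at most one, and these tuples form a
convex set. For Hermitian $K_i$ put $R_i=(X_i+\mu_i)^{-1}$ and
\[
A_i(z)=(X_i+zK_i)(X_i+zK_i+\mu_i)^{-1}.
\]
At $z=0$ we have $A_i'=\mu_iR_iK_iR_i$ and $A_i''=-2\mu_iR_iK_iR_iK_iR_i.$
Since $(1-p_i)/p_i=2\lambda_i/\mu_i,$ it follows that
\[
\frac{1-p_i}{p_i}\,A_i'A_i^{-1}A_i'
=2\mu_i\,R_iK_i\bigl(\lambda_iX_i^{-1}R_i\bigr)K_iR_i\le-A_i''.
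\]
By Proposition~\ref{hessian} the second derivative
$d^2f(A)(A',A')+\sum_id_if(A)(A_i'')$ of $f(A(z))$ is negative semi-definite.
\end{proof}

The class of functions in Theorem~\ref{liebthm}(a) is the largest possible in the
following sense. If $f\ge0$ and $f(c_1t_1^{p_1},\dots,c_kt_k^{p_k})$ is operator
concave for all $c\in\R_+^k$ and all admissible exponents, then $f$ is operator
increasing. Indeed, take one exponent equal to one and apply (B).

\section{Appendix}

Positive semi-definiteness of the generalized Hessian matrices of
\cite{hansen97} is sufficient for matrix convexity, and it is conjectured in
\cite[Section 3.1]{hansen06} to be necessary. The following example shows that it
is not, and explains why the results above cannot be reached by that test.

\begin{proposition}
The operator convex function $f(t,s)=-\sqrt{ts}$ has a generalized Hessian matrix
of order $(2,2)$ which is not positive semi-definite.
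\end{proposition}

\begin{proof}
Take the data set $\{1,4\}\times\{1,4\}$ and the base point $(1,1).$ The divided
differences of the square root are $[1,4]=1/3$ and $[1,4,4]=-1/36.$ In the
notation of \cite{hansen06}, the generalized Hessian matrix therefore has the
principal submatrix
\[
\begin{pmatrix}2[1,4,4\,|\,1]_f&[1,4\,|\,1,4]_f\\[0.5ex]
[1,4\,|\,1,4]_f&2[1\,|\,1,4,4]_f\end{pmatrix}
=\frac1{18}\begin{pmatrix}1&-2\\-2&1\end{pmatrix},
\]
whose determinant is negative.
\end{proof}

\end{document}
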